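\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\lc}{\lesssim}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The best constant in the variation norm Carleson theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L^p$ norm of the $r$-variation of the partial sums of Fourier series and integrals is comparable to $p+\sqrt{p/(r-2)}+(p-r')^{-1/p}$, uniformly over all admissible exponents with $p$ bounded away from $1$. For each $r$ we also find the exact asymptotics of this norm as $p\to\infty$. In particular, the best constant in the Carleson--Hunt inequality is asymptotic to $4p/\pi^2$.
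\end{abstract}
\maketitle

\section{Introduction}

Let $e(x)=e^{2\pi ix}$. For a function $f$ on $\T=\R/\mathbb Z$ or on $\R$, and a bounded interval $I$, put
\[
S_If(x)=\sum_{k\in I}\widehat f_k\,e(kx)\qquad\text{or}\qquad S_If(x)=\int_I\widehat f(\eta)e(\eta x)\,d\eta ,
\]
and let $S_n=S_{[-n,n]}$. The theorem of Carleson \cite{C} and Hunt \cite{H} is the inequality
\begin{equation}\label{CH}
\big\|\sup_n|S_nf|\big\|_{L^p(\T)}\le C_p\|f\|_{L^p(\T)},\qquad 1<p<\infty .
\end{equation}
Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW} replaced the supremum by the $r$-variation
\[
V^rf(x)=\sup\Big(\sum_j|S_{I_j}f(x)|^r\Big)^{1/r},
\]
where $\{I_j\}$ runs over all finite families of disjoint intervals, with the usual change for $r=\infty$. They proved that
\begin{equation}\label{VC}
\|V^rf\|_p\le A_{p,r}\|f\|_p,\qquad r>2,\quad r'<p<\infty,
\end{equation}
and that $V^r$ maps $L^{r',1}$ to $L^{r',\infty}$ for $2<r<\infty$. From now on $C_p$ and $A_{p,r}$ are the best constants. The number $A_{p,r}$ is the same for $\T$ and $\R$, and the best constant for the $r$-variation of the sequence $S_nf$ lies between $A_{p,r}$ and $2A_{p,r}$; see Appendix \ref{transference}.

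The range of exponents in \eqref{VC} cannot be enlarged. Our aim is to determine the constant.

\begin{theorem}\label{order}
Let $p_*>1$. For $p_*\le p<\infty$ and $\max\{2,p'\}<r\le\infty$,
\begin{equation}\label{formula}
A_{p,r}\approx p+\sqrt{\frac p{r-2}}+\frac1{(p-r')^{1/p}} ,
\end{equation}
with implicit constants depending only on $p_*$.
\end{theorem}

Thus for $2<r\le100$, say, \eqref{formula} holds with absolute constants in the whole range $r'<p<\infty$. For fixed $r$ and large $p$ the first term dominates, and we can identify its coefficient. Let
\begin{equation}\label{Lambda}
\Lambda_r=\frac1\pi\sup\int_0^1\Big|\sum_{j=1}^n\alpha_j\big(e(k_jz)-e(k_{j-1}z)\big)\Big|\,dz ,
\end{equation}
the supremum being over all $n$, all integers $k_0\le\dots\le k_n$, and all $\alpha\in\mathbb C^n$ with $\|\alpha\|_{\ell^{r'}}\le1$. The triangle inequality and Parseval's identity give $4/\pi^2=\Lambda_\infty\le\Lambda_r\le2/\pi$ for $r>2$.

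\begin{theorem}\label{asymp}
For $2<r\le\infty$ we have $\lim_{p\to\infty}A_{p,r}/p=\Lambda_r$.
\end{theorem}

The lower bound is given by fixed multipliers $\sum\alpha_j\one_{I_j}$. So letting the intervals depend on $x$ costs nothing to leading order. The case $r=\infty$ has the following consequences.

\begin{corollary}\label{hunt}
As $p\to\infty$, $C_p=(4/\pi^2+o(1))\,p$. Moreover
\[
\sup_{\|f\|_\infty\le1}\int_\T\exp\big(\gamma\sup_n|S_nf|\big)\,dx
\]
is finite for $\gamma<\pi^2/4$ and infinite for $\gamma>\pi^2/4$.
\end{corollary}

In particular, the bound $\cot(\pi/2p)\sim2p/\pi$ which a single $S_I$ inherits from the Hilbert transform (cf.\ \cite{DL}) is not attained for large $p$.

Theorem \ref{order} rests on a pointwise estimate. Let $0<\kappa\le1/2$. A \emph{$\kappa$-sparse family} with root $Q_0$ consists of a dyadic interval $Q_0$, its children, their children, and so on, where the children of $Q$ are disjoint dyadic subintervals of total length at most $\kappa|Q|$. Let $M$ be the uncentered maximal operator and $M_qf=(M|f|^q)^{1/q}$.

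\begin{theorem}\label{sparse}
Let $2<r\le3$, let $Q_0$ be dyadic, and let $f\in L^2(\R)$ be supported in $3Q_0$. There is a $\frac12$-sparse family $\cQ$ with root $Q_0$ such that, with $a_Q=\inf_QM_2f$ and an absolute constant $C$,
\[
V^rf\le C\sum_{Q\in\cQ}a_Q\one_Q+\frac C{\sqrt{r-2}}\Big(\sum_{Q\in\cQ}a_Q^r\one_Q\Big)^{1/r}\qquad\text{a.e. on }Q_0 .
\]
\end{theorem}

The point is that the large factor multiplies only the $\ell^r$ sum. A sparse bound of the usual form, even with the best possible constant, would give only $A_{p,r}\lc p/\sqrt{r-2}$ for large $p$.

The closest earlier result is the sparse bound of Di Plinio, Do and Uraltsev \cite{DDU}. It gives $A_{p,r}=O_r(p)$ as $p\to\infty$, with unspecified dependence on $r$. Exponential integrability for some $\gamma>0$ goes back to Hunt \cite{H}. Lewko and Lewko \cite{LL} showed that the $L^2$ norm of $V^2$ on trigonometric polynomials of degree $N$ has order $\sqrt{\log N}$. Fragkos and Krause \cite{FK1} found the sharp growth as $r\downarrow2$ in a different problem, where the variation is taken in the truncation of a modulated singular integral; there it is only $\sqrt{\log(1/(r-2))}$.

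We do not prove that the upper bound in \eqref{formula} is uniform as $p\to1$. By Yano's extrapolation theorem this would imply that $V^\infty$ maps $L\log L(\T)$ to $L^1(\T)$, which is stronger than the convergence theorem announced in \cite{O}. For weak type bounds near $p=1$ see \cite{DF}. We also leave open the case $\gamma=\pi^2/4$ of Corollary \ref{hunt}.

Section \ref{lower} contains the lower bounds. In Sections \ref{trees} and \ref{jumps} we treat $p=2$ by counting jumps. The orthogonality arguments there are variants of those of Lacey and Thiele \cite{LT}. The scheme of Section \ref{trees}, with one exceptional set for each selected frequency and a bounded replacement for $f$, is close to the proof of Carleson's theorem in \cite{FK2}. Section \ref{aux} has three auxiliary estimates, and Theorems \ref{sparse} and \ref{order} are proved in Section \ref{conclusion}. The stopping time is of the kind used by Lerner \cite{Le}, but each interval also carries a record of the frequencies which were important for its ancestors. Another such record gives Theorem \ref{asymp} in Section \ref{large}. We use the results of \cite{C,H,OSTTW} stated above.

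\medskip
\noindent{\it Some notation.} Implicit constants are absolute unless we say otherwise. We put $L=r/(r-2)$, so that $2/r=1-1/L$. A \emph{scale} is an integer power of $2$; the letters $s,t$ denote scales, and sums over them run over scales. On $\R$, frequency intervals with only an endpoint in common count as disjoint. We write $f_Q=f\one_{3Q}$ and
\[
\osc_\omega f(x)=\sup_{I\subset\omega}|S_If(x)| .
\]
The operator with Fourier multiplier $m$ is $m(D)$. From Section \ref{trees} on we work on $\R$.

\section{Optimality of the constants}\label{lower}

\subsection*{The first term}
Let $U$ be one of the trigonometric polynomials in \eqref{Lambda}. Then $k(z)=U(z)/(2\pi iz)$ is the kernel of $\sum\alpha_jS_{[k_{j-1},k_j]}$ on $\R$, so $|k*f|\le V^rf$. For $p\ge2$ take $f(y)=\overline{\sgn k(-y)}\,|y|^{-1/p}$ on $1<|y|<e^{p^2}$, and $f=0$ elsewhere. Then $\|f\|_p=(2p^2)^{1/p}$. For $|x|\le1/p$ and $|y|>1$ we have $k(x-y)=k(-y)+O_U(1/(p|y|))$. Since $U$ is periodic,
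\[
k*f(x)=\frac1{2\pi}\int_{1<|y|<e^{p^2}}\frac{|U(y)|}{|y|^{1+1/p}}\,dy+O_U(1)=\frac p\pi\|U\|_{L^1(\T)}+O_U(1).
\]
Hence
\begin{equation}\label{fixed}
\|k*f\|_p\ge\big(\pi^{-1}\|U\|_{L^1(\T)}-o(1)\big)\,p\,\|f\|_p\qquad(p\to\infty).
\end{equation}
This proves $\liminf A_{p,r}/p\ge\Lambda_r$. As $A_{p,r}\ge A_{p,\infty}\ge1$, it also gives $A_{p,r}\gtrsim p$.

\subsection*{The second term}
On $\T$ let $g(x)=cN^{-1/2}\sum_{|k|\le N}e(kx-k^2/(2N))$. By van der Corput's second derivative test, $|g|\le1$ for a small absolute $c$. Let $|x|\le1/2$ and $1\le j\le N/1000$. The integers $k>Nx$ with $j\le(k-Nx)^2/(2N)\le j+1/8$ form an interval of $\approx\sqrt{N/j}$ points, on which the phase varies by at most $1/8$. This gives disjoint increments of size $\gtrsim j^{-1/2}$. For large $N$ we therefore have $V^rg\gtrsim L^{1/r}\approx\sqrt L$ everywhere.

Let $n=\lceil p\rceil$. Choose a trigonometric polynomial $0\le\chi\le1$ with $\int\chi\le1/2$ and $\chi\ge1-1/(2n)$ on an interval of length $1/4$. Put $f_0=0$, $B=2N+1$ and
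\[
f_{j+1}(x)=(1-\chi(Bx))g(x)+\chi(Bx)e(B_j'x)f_j(B_jx),
\]
where the integer $B_j$ is large and the integer $B_j'$ is much larger. Then $|f_j|\le1$. The part of $f_{j+1}$ with spectrum in $[-N,N]$ is $(1-\int\chi)g$. The spectrum of the second summand lies to the right of that of the first, in separated blocks, one for each frequency of $f_j$. Therefore
\[
V^rf_{j+1}(x)^r\ge2^{-r}V^rg(x)^r+\chi(Bx)^r\,V^rf_j(B_jx)^r .
\]
Let $E_0=\T$ and $E_{j+1}=\{x:\chi(Bx)\ge1-1/(2n),\ B_jx\in E_j\}$. For large $B_j$ we have $|E_{j+1}|\ge|E_j|/5$. On $E_n$ the recursion gives $V^rf_n\ge\frac14n^{1/r}\inf V^rg$. Thus $A_{p,r}\gtrsim p^{1/r}\sqrt L$. For $p\le L$ this is comparable to $\sqrt{pL}$, and for $p>L$ we already know that $A_{p,r}\gtrsim p>\sqrt{pL}$.

\subsection*{The third term}
This comes from the example in \cite[\S2]{OSTTW}. The de la Vall\'ee-Poussin kernel $f$ of order $N$ satisfies $\|f\|_p\lc N^{1/p'}$ and $V^rf(x)\gtrsim N^{1/r}x^{-1/r'}$ for $8/N\le x\le1/8$. Letting $N\to\infty$ we get
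\[
A_{p,r}\gtrsim\Big(\int_8^\infty u^{-p/r'}du\Big)^{1/p}\gtrsim(p-r')^{-1/p}.
\]

\section{Tops and the tree estimate}\label{trees}

Fix an even smooth function $\varphi$, nonincreasing on $[0,\infty)$, with $\one_{[-1,1]}\le\varphi\le\one_{[-2,2]}$. Let $P_{\xi,t}=\varphi(t(D-\xi))$, and let $R^\pm_{\xi,t}$ be obtained by restricting this multiplier to $\pm(\eta-\xi)>0$. Then $R^+_{\xi,t}$ is an average of the operators $S_{[\xi,\xi+u/t]}$, $1\le u\le2$, and the kernel of $R^\pm_{\xi,t}$ is
\begin{equation}\label{kernel}
\pm\frac{e(\xi z)}{2\pi iz}\big(\rho(\pm z/t)-1\big),\qquad\rho(z)=-\int_1^2\varphi'(u)e(uz)\,du .
\end{equation}
Here $\rho$ is a Schwartz function with $\rho(0)=1$. The operator $\Delta^\pm_{\xi,t}=R^\pm_{\xi,t}-R^\pm_{\xi,2t}$ has a smooth multiplier supported in the \emph{band} $\xi\pm[1/(2t),2/t]$. Let $\widetilde\Delta^\pm_{\xi,t}=\psi(\pm t(D-\xi))$, where $\psi$ is smooth, supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$.

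Fix $f\in L^2(\R)$ and put
\[
F(x,\xi,t)=\sup_y\,(1+|x-y|/t)^{-1}|P_{\xi,t}f(y)| .
\]
If $m$ is supported in $[-1,1]$, then $m=m\varphi$, and the decay of the kernel gives
\begin{equation}\label{peetre}
|m(t(D-\xi))f(y)|\lc\|m\|_{C^3}(1+|x-y|/t)F(x,\xi,t).
\end{equation}
In the same way, from $\Delta^\pm_{\xi,t}=\widetilde\Delta^\pm_{\xi,t}(P_{\xi,t}-P_{\xi,2t})$,
\begin{equation}\label{peetre2}
|\Delta^\pm_{\xi,t}f(y)|\lc(1+|x-y|/t)\big(F(x,\xi,t)+F(x,\xi,2t)\big).
\end{equation}

A \emph{top} is a pair $(I,\theta)$, with $I$ a dyadic interval and $\theta\in\R$. It \emph{covers} $(x,\xi,t)$ if $x\in I$, $t\le|I|$ and $|\xi-\theta|\le4/t$. An uncovered triple stays uncovered when $t$ increases. The \emph{length} of a family of tops is $\sum|I|$.

\begin{lemma}\label{cover}
For each $\sigma>0$ there is a family of tops of length $\lc\sigma^{-2}\|f\|_2^2$ covering every triple with $F(x,\xi,t)>\sigma$.
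\end{lemma}

\begin{proof}
First consider the triples with $|P_{\xi,t}f(y)|>\sigma$. Their scales are bounded above. Working downward in scale, choose at each scale a maximal collection of them such that all chosen rectangles $[y_i-t_i,y_i+t_i]\times[\xi_i-2/t_i,\xi_i+2/t_i]$ are disjoint. For each such triple there is then an $i$ with $t\le t_i$, $|y-y_i|\le2t_i$ and $|\xi-\xi_i|\le4/t$.

Let $\phi_i(y)=e(\xi_i(y-y_i))\check\varphi((y-y_i)/t_i)$, so that $|\langle f,\phi_i\rangle|>\sigma t_i$. For $t_j\le t_i$ we have $|\langle\phi_i,\phi_j\rangle|\lc t_j(1+|y_i-y_j|/t_i)^{-2}$. This product vanishes unless the $j$th frequency interval contains an endpoint of the $i$th. For a given endpoint the corresponding spatial intervals are disjoint, so $\sum_{j:t_j\le t_i}|\langle\phi_i,\phi_j\rangle|\lc t_i$. For any finite subcollection and suitable unimodular $c_i$ it follows that
\[
\sigma\sum t_i\le\|f\|_2\Big\|\sum c_i\phi_i\Big\|_2\lc\|f\|_2\Big(\sum t_i\Big)^{1/2}.
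\]
Thus $\sum t_i\lc\sigma^{-2}\|f\|_2^2$.

If $F(x,\xi,t)>\sigma$, then $|P_{\xi,t}f(y)|>2^k\sigma$ for some $k\ge0$ and some $y$ with $|x-y|\le2^{k+1}t$. So we make the selection at each height $2^k\sigma$, and pair $\xi_i$ with the dyadic intervals of length $2^{k+2}t_i$ which come within $2^{k+2}t_i$ of $y_i$. The total length is $\lc\sum_k2^k(2^k\sigma)^{-2}\|f\|_2^2$.
\end{proof}

The next lemma is our tree estimate.

\begin{lemma}\label{tree}
Let $(I,\theta)$ be a top, $\sigma>0$ and $u\ge1$. Call a dyadic interval $J\subset I$ exceptional if, for some $x\in J$ and one of the signs,
\[
F(x,\theta,t)\le\sigma\ \text{ for }|J|\le t\le|I|,\qquad\text{and}\qquad|(R^\pm_{\theta,|J|}-R^\pm_{\theta,|I|})f(x)|>u\sigma .
\]
Then the union of the exceptional intervals has measure $\lc u^{-4}|I|$.
\end{lemma}

\begin{proof}
We may take $\sigma=1$, $\theta=0$ and the sign $+$, and we omit $\theta$ from the notation. It suffices to treat intervals of length at least $s_0$, uniformly in $s_0$. Let $\tau(y)$ be the infimum of $s+|x-y|$ over all $x\in I$ and $s_0\le s\le|I|$ such that $F(x,0,t)\le1$ for $s\le t\le|I|$. (If there are no such pairs there is nothing to prove.) The function $\tau$ is $1$-Lipschitz. If $t<|I|$ and $\tau(z)<2t$, then by \eqref{peetre2}
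\begin{equation}\label{growth}
|P_tf(y)|+|P_{2t}f(y)|+|\Delta_t^\pm f(y)|\lc1+|y-z|/t\qquad(y\in\R).
\end{equation}
All sums below are over $t<|I|$. The functions $\chi_t=\min\{1,(2-\tau/t)_+\}$ increase with $t$, and vanish for small $t$. Summation by parts and \eqref{growth} show that
\[
b:=\sum_t\chi_t(\Delta_t^++\Delta_t^-)f=\sum_t(\chi_t-\chi_{t/2})P_tf-\chi_{|I|/2}P_{|I|}f
\]
satisfies $|b|\lc\one_{3I}$.

Put $v_t^\pm=\widetilde\Delta_t^\pm(\chi_t\Delta_t^\pm f)$, so that $|v_t^\pm|\lc1$. The difference $v_t^\pm(x)-\chi_t(x)\Delta_t^\pm f(x)$ is the integral of $(\chi_t(y)-\chi_t(x))\Delta_t^\pm f(y)$ against the kernel of $\widetilde\Delta^\pm_t$. If $\chi_t(y)\ne\chi_t(x)$, a point of $Z_t=\{t<\tau<2t\}$ lies between $x$ and $y$. By \eqref{growth},
\[
|v_t^\pm-\chi_t\Delta_t^\pm f|\lc\delta_t:=(1+\dist(\cdot,Z_t)/t)^{-2}\lc\big(M\one_{\{t/2<\tau<3t\}}\big)^2 .
\]
The sets on the right lie in $4I$ and have bounded overlap. The vector valued maximal inequality \cite{FS} in $L^8(\ell^2)$ gives $\|\sum\delta_t\|_4\lc|I|^{1/4}$. The function $v=\sum v_t^+$ is the Riesz projection of $\sum(v_t^++v_t^-)=b+O(\sum\delta_t)$, so $\|v\|_4\lc|I|^{1/4}$ as well.

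Let $J$ be exceptional, with point $x$, and let $s=|J|$. Then $\chi_t(x)=1$ for $t\ge s$. Comparing spectra, we have $\sum_{t\ge s}v_t^+=P_sv+O(1)$. Hence
\[
u<\Big|\sum_{t\ge s}\Delta_t^+f(x)\Big|\lc1+|P_sv(x)|+\sum_{t\ge s}\delta_t(x)\lc1+\inf_J\Big(Mv+\sum_t\delta_t\Big).
\]
Chebyshev's inequality gives the claim for large $u$, and for bounded $u$ it is trivial.
\end{proof}

We can now extend Lemma \ref{cover} to the discontinuous multipliers.

\begin{proposition}\label{rough}
There is a family $\cT$ of tops of length $\lc\|f\|_2^2$ such that
\begin{equation}\label{small}
F(x,\xi,t)+|R^+_{\xi,t}f(x)|+|R^-_{\xi,t}f(x)|\lc1
\end{equation}
whenever $(x,\xi,t)$ is not covered by $\cT$.
\end{proposition}

\begin{proof}
By Lemma \ref{cover} there are families $\cT_0\subset\cT_1\subset\cdots$ such that $\cT_k$ covers $\{F>2^{-k}\}$ and has length $\lc4^k\|f\|_2^2$. For $k\ge1$ and $(I,\theta)\in\cT_k$ apply Lemma \ref{tree} with $\sigma=2^{1-k}$ and $u=2^{3k/4}$. Let $\cT$ consist of $\cT_0$ and all the tops $(J,\theta)$ with $J$ maximal exceptional. Its length is $\lc\sum_k4^k2^{-3k}\|f\|_2^2$.

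Suppose that $(x,\xi,t)$ is not covered by $\cT$. Let $t_k$ be the least scale $\ge t$ such that $(x,\xi,t_k)$ is not covered by $\cT_k$. Then $t=t_0\le t_1\le\cdots$, and $F(x,\xi,s)\le2^{-k}$ for $s\ge t_k$. Also $R^\pm_{\xi,t_k}f(x)\to0$, since either $t_k\to\infty$ or $P_{\xi,t_k}f=0$ for large $k$. So it suffices to show that
\begin{equation}\label{block}
\Big|\sum_{t_{k-1}\le s<t_k}\Delta^\pm_{\xi,s}f(x)\Big|\lc2^{-k/4}.
\end{equation}
Each term is $O(2^{-k})$ by \eqref{peetre2}. We may therefore assume $t_k\ge16t_{k-1}$ and keep only the scales $4t_{k-1}\le s\le t_k/4$.

Some $(I,\theta)\in\cT_k$ covers $(x,\xi,t_k/2)$, so $|\xi-\theta|\le8/t_k$. By \eqref{peetre} at scale $s/4$, replacing $\xi$ by $\theta$ changes the term of scale $s$ by $O(2^{-k}s/t_k)$. These errors sum to $O(2^{-k})$, and we are left with $(R^\pm_{\theta,4t_{k-1}}-R^\pm_{\theta,t_k/2})f(x)$.

For $s\ge2t_{k-1}$, a top covering $(x,\theta,s)$ also covers $(x,\xi,t_{k-1})$, because $4/s+8/t_k\le4/t_{k-1}$. Such a top is not in $\cT_{k-1}$, so $F(x,\theta,s)\le2^{1-k}$ for all these $s$. The dyadic intervals of lengths $4t_{k-1}$ and $t_k/2$ containing $x$ are not exceptional for $(I,\theta)$, since otherwise $\cT$ would cover $(x,\xi,t)$. The remaining expression is thus at most $2u\sigma=4\cdot2^{-k/4}$ in modulus, which proves \eqref{block}.
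\end{proof}

\section{Counting jumps}\label{jumps}

Let $N_\lambda f(x)$ be the supremum of the number of disjoint intervals $I$ with $|S_If(x)|>\lambda$. For a sequence $(c_s)$, let $N_\lambda(c_s)$ be the supremum of the number of pairs $s_1<s_1'\le s_2<s_2'\le\cdots$ with $|c_{s_j}-c_{s_j'}|>\lambda$. We use the jump form of L\'epingle's inequality for smooth averages (see \cite{B,JSW}):
\begin{equation}\label{lepingle}
\int N_1\big(P_{\theta,s}v(x)\big)\,dx\lc\|v\|_2^2 .
\end{equation}

\begin{proposition}\label{jump}
For $f\in L^2(\R)$ and $\lambda>0$ we have $\int N_\lambda f\lc\lambda^{-2}\|f\|_2^2$.
\end{proposition}

\begin{proof}
By homogeneity we may take $\lambda$ to be a large absolute constant. Go through the family of Proposition \ref{rough} in order of decreasing $|I|$. Discard $(I,\theta)$ if a top $(I',\theta')$ already retained has $I\subset I'$ and $|\theta-\theta'|\le1/|I|$. From now on only retained tops are considered. Distinct tops satisfy
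\begin{equation}\label{sep}
I\subset I'\ \Longrightarrow\ |\theta-\theta'|>1/|I| .
\end{equation}
Call $(x,\xi,t)$ \emph{free} if no top has $x\in I$, $t\le|I|$ and $|\xi-\theta|\le5/t$. Free triples satisfy \eqref{small}. If $(x,\eta,t)$ is free for all $\eta$ in a compact interval $\omega$, then
\begin{equation}\label{whitney}
\osc_\omega f(x)\lc1+t|\omega| .
\end{equation}
Indeed, it suffices to consider $[\xi,\xi']\subset\omega$ of length at most $4/t$. Choose $s\ge t$ with $4\le s(\xi'-\xi)<8$. The multiplier of $S_{[\xi,\xi']}-R^+_{\xi,s}-R^-_{\xi',s}$ is smooth at scale $1/s$ and supported in $[\xi,\xi']$, so \eqref{peetre} applies after a partition of unity.

\medskip
\noindent{\it Reduction to lacunary sums.}
Let $\Theta(x)$ be the set of frequencies of the tops with $x\in I$. Then $\int\#\Theta\lc\|f\|_2^2$. For a top $T=(I,\theta)$ and $t\le|I|$ put
\[
G_{T,t}=\{x\in I:\Theta(x)\cap(\theta,\theta+8/t]=\emptyset\},\qquad h_{T,t}=\one_{G_{T,t}}\Delta^+_{\theta,t}f ,
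\]
and put $h_{T,t}=0$ for $t>|I|$. If $x\in G_{T,t}$, then $(x,\eta,16t)$ is free for all $\eta$ in the band of $\Delta^+_{\theta,t}$. By \eqref{peetre} and a partition of unity,
\begin{equation}\label{hbound}
|\Delta^+_{\theta,t}f(y)|\lc1+|x-y|/t\qquad(x\in G_{T,t},\ y\in\R).
\end{equation}
In particular $|h_{T,t}|\lc1$.

Fix $x$ with $\Theta(x)$ finite. If $\Theta(x)$ is empty, then $N_\lambda f(x)=0$ by \eqref{whitney} with small $t$. Otherwise cut the line at the points of $\Theta(x)$ and at the midpoints between them. At most $2\#\Theta(x)$ intervals of a disjoint family have a cut in their interior. By symmetry it suffices to count jumps in the pieces $[\theta,\theta+g/2]$. Here $T=(I,\theta)$ is a top with $x\in I$, and $g\le\infty$ is the distance from $\theta$ to the next point of $\Theta(x)$ on the right.

Let $\Psi(d)=S_{[\theta,\theta+d]}f(x)$ for $0<d\le g/2$. By \eqref{whitney}, $\Psi$ changes by $O(1)$ when $d$ changes by a bounded factor. By \eqref{sep}, the triple $(x,\eta,16|I|)$ is free when $|\eta-\theta|\le1/(2|I|)$. Hence $\Psi(d)=O(1)$ for $d\le4/|I|$. Also $R^+_{\theta,s}f(x)=\Psi(1/s)+O(1)$ when $s>8/g$. These facts give
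\begin{equation}\label{lac}
\Psi(d)=\sum_{t\ge1/d}h_{T,t}(x)+O(1).
\end{equation}
Indeed, if no scale $t\le|I|$ has both $t\ge1/d$ and $t>8/g$, then the sum vanishes and $d\le4/|I|$. Otherwise the least such scale $s$ has $1\le sd\le8$, and the sum is $(R^+_{\theta,s}-R^+_{\theta,2|I|})f(x)$. By \eqref{lac} it remains to prove
\begin{equation}\label{goal}
\sum_T\int N_3\Big(\sum_{t\ge s}h_{T,t}(x)\Big)dx\lc\|f\|_2^2 .
\end{equation}

\medskip
\noindent{\it The energy.}
We claim that
\begin{equation}\label{energy}
\sum_{T,t}\|h_{T,t}\|_2^2\lc\|f\|_2^2 .
\end{equation}
Let $\mathcal E$ be a finite subsum. Then $\mathcal E=\langle f,\sum\Delta^+_{\theta,t}h_{T,t}\rangle$, and so
\[
\mathcal E^2\lc\|f\|_2^2\sum\iint|h_{T,t}(x)||h_{T',t'}(y)|\,\frac{dx\,dy}{t(1+|x-y|/t)^3},
\]
where we sum over pairs from the subsum with $t'\le t$ and intersecting bands. For fixed $y$, the bands of the pairs $(T',t')$ with $y\in G_{T',t'}$ have overlap at most $3$, since different tops use different gaps of $\Theta(y)$. By Schur's test, the terms with $t'\ge t/4$ contribute $O(\mathcal E)$ to the sum.

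If $t'\le t/8$ and the bands meet, then $0<\theta-\theta'\le2/t'$, so $G_{T',t'}\cap I=\emptyset$. For fixed $T,t,y$ at most six such terms are nonzero, because the longer band contains an endpoint of the shorter one. These terms therefore contribute
\[
\lc\sum_T\sum_{t\le|I|}\int_I\int_{\R\setminus I}\frac{dy\,dx}{t(1+|x-y|/t)^3}\lc\sum_T\sum_{t\le|I|}t\lc\|f\|_2^2 .
\]
Thus $\mathcal E^2\lc\|f\|_2^2(\mathcal E+\|f\|_2^2)$, which proves \eqref{energy}.

\medskip
\noindent{\it The boundaries.}
Next we show that
\begin{equation}\label{boundary}
\sum_T\sum_{t\le|I|}t\,\#\partial G_{T,t}\lc\|f\|_2^2 .
\end{equation}
A nonempty $G_{T,t}$ is obtained from $I$ by removing the intervals $I'$ of the tops with $0<\theta'-\theta\le8/t$. Those $I'$ which meet $I$ are proper subintervals, and $|I'|>t/8$ by \eqref{sep}. Charge each maximal removed interval $I'$ to the top $T'=(I',\theta')$ with the least such $\theta'$. Then $\theta$ is the largest frequency below $\theta'$ among the tops whose intervals contain $I'$. So $T'$ determines $T$, and $T'$ is charged at most once for each $t<8|I'|$. Summing in $t$, and counting the endpoints of $I$ too, we get \eqref{boundary}.

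\medskip
\noindent{\it Proof of \eqref{goal}.}
Fix $T$ and omit it from the notation. Put $v_t=\widetilde\Delta^+_{\theta,t}h_t$ and $v=\sum v_t$. The difference $v_t(x)-h_t(x)$ is the integral of $(\one_{G_t}(y)-\one_{G_t}(x))\Delta^+_{\theta,t}f(y)$ against the kernel of $\widetilde\Delta^+_{\theta,t}$. By \eqref{hbound} it is $O((1+\dist(x,\partial G_t)/t)^{-2})$, so $\|v_t-h_t\|_1\lc t\,\#\partial G_t$. Now
\[
N_3\Big(\sum_{t\ge s}h_t\Big)\lc N_1(P_{\theta,s}v)+\sum_s\Big|P_{\theta,s}v-\sum_{t\ge s}v_t\Big|^2+\sum_t|v_t-h_t| .
\]
By \eqref{lepingle} and Plancherel's theorem, the first two terms have integral $\lc\sum_t\|h_t\|_2^2$. Sum over $T$ and apply \eqref{energy} and \eqref{boundary}.
\end{proof}

\begin{corollary}\label{L2}
For $r>2$ we have $A_{2,r}\lc\sqrt L$.
\end{corollary}

\begin{proof}
We may assume $r\le3$. Let $k\ge0$ and split $f$ at the heights $\lambda$ and $4^k\lambda$. Apply \eqref{VC} with $p=r=4$, Proposition \ref{jump}, and \eqref{VC} with $p=3/2$, $r=\infty$, to the three parts. This gives
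\[
\int\min\{N_{3\lambda}f,2^k\}\lc\int_{|f|\le\lambda}\frac{|f|^4}{\lambda^4}+\int_{\lambda<|f|\le4^k\lambda}\frac{|f|^2}{\lambda^2}+2^k\int_{|f|>4^k\lambda}\frac{|f|^{3/2}}{\lambda^{3/2}} .
\]
Summing over $\lambda\in2^{\mathbb Z}$, we get $\sum_\lambda\lambda^2\int\min\{N_{3\lambda}f,2^k\}\lc(1+k)\|f\|_2^2$. For integers $N\ge0$ we have $N^{2/r}\lc L^{-1}\sum_{k\ge0}2^{-k/L}\min\{N,2^k\}$, as one sees from the terms with $2^k\ge N$. Since $(V^rf)^2\lc\sum_\lambda\lambda^2(N_{3\lambda}f)^{2/r}$, we conclude that
\[
\|V^rf\|_2^2\lc L^{-1}\sum_{k\ge0}(1+k)2^{-k/L}\|f\|_2^2\lc L\|f\|_2^2 .\qedhere
\]
\end{proof}

\section{Three auxiliary estimates}\label{aux}

The first estimate localizes the operators. Let $Q$ be dyadic and $I=[\xi,\xi']$. We call an operator \emph{$Q$-regular on $I$} if it is
\[
R^+_{\xi,t}-R^+_{\xi,|Q|}\quad\text{or}\quad R^-_{\xi',t}-R^-_{\xi',|Q|},\qquad\text{where }t<|Q|\text{ and }|I|=2/t,
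\]
or if it is $S_I-R^+_{\xi,|Q|}-R^-_{\xi',|Q|}$, where $|I|\ge4/|Q|$. Recall the large sieve inequality: if $g$ is supported in an interval of length $s$ and the points $\zeta_j$ are $1/s$-separated, then
\begin{equation}\label{sieve}
\sum_j|\widehat g(\zeta_j)|^2\lc s\|g\|_2^2 .
\end{equation}

\begin{lemma}\label{local}
Let $B_j$ be $Q$-regular on disjoint intervals $I_j$. Let $x',x_j\in\overline Q$ satisfy $|x_j-x'||I_j|\le4$. Then
\[
|B_jf(x_j)|\le C\osc_{I_j}f_Q(x')+\tau_j,\qquad\text{where }\|\tau\|_{\ell^2}\lc\inf_QM_2f .
\]
\end{lemma}

\begin{proof}
Let $m_j$ be the multiplier of $B_j$. The function $m_j(\eta)e((x_j-x')\eta)$ is supported in $I_j$ and has total variation $O(1)$. Integration by parts gives $|B_jf_Q(x_j)|\lc\osc_{I_j}f_Q(x')$.

To estimate $\tau_j=|B_j(f-f_Q)(x_j)|$ we take $Q=[0,1)$. By \eqref{kernel}, the kernel of $B_j$ is a sum of two terms $\pm e(\zeta_jz)\rho(\pm z/t_j)/(2\pi iz)$, where $\zeta_j$ is an endpoint of $I_j$ and $t_j\le1$. The left endpoints are $1$-separated, and so are the right ones. On $[n,n+1]$, $|n|\ge2$, the function $y\mapsto\rho(\pm(x_j-y)/t_j)/(x_j-y)$ and its derivative are $O(n^{-2})$. Integrating by parts, we bound the contribution of $[n,n+1]$ to such a term by
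\[
Cn^{-2}\Big(|\widehat{f\one_{[n,n+1]}}(\zeta_j)|+\int_n^{n+1}|\widehat{f\one_{[n,u]}}(\zeta_j)|\,du\Big).
\]
By \eqref{sieve}, its $\ell^2$ norm in $j$ is $\lc|n|^{-3/2}\inf_QM_2f$. Now sum in $n$.
\end{proof}

The second estimate is responsible for the absence of a large factor in the first term of Theorem \ref{sparse}. Let $W:\R\to[0,\Gamma]$ be nondecreasing, and write $W[\xi,\xi']=W(\xi')-W(\xi)$. Call $I=[\xi,\xi']$ \emph{concentrated} with respect to $W$ and $Q$ if
\[
|I|\ge2/|Q|\qquad\text{and}\qquad W[I]<2W[\xi,\xi+2/|Q|] .
\]

\begin{lemma}\label{conc}
Let $r\ge2$ and $g\in L^2(\R)$. There is a function $\Phi$ with $\|\Phi\|_2\lc\|g\|_2$ such that, for every $x$ and every family of disjoint concentrated intervals,
\[
\sum_jW[I_j]^{1/r'}\osc_{I_j}g(x)\le\Gamma^{1/r'}\Phi(x).
\]
\end{lemma}

\begin{proof}
We may assume $|Q|=1$ and $\Gamma=1$, and then $r=2$. For $n\in\mathbb Z$ put $\mu_n=W[n,n+1]$, and consider the interval
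\[
\Omega_n=\{\eta\ge n-2:W(\eta)\le W(n+1)+6\mu_n\}.
\]
Given a concentrated $I=[\xi,\xi']$, choose $n\in\lfloor\xi\rfloor+\{0,1,2\}$ with $\mu_n$ largest. Then $W[I]<6\mu_n$ and $I\subset\Omega_n$. Each $n$ arises from at most two members of a disjoint family. So we can take $\Phi=2\sqrt6\sum_n\mu_n^{1/2}\osc_{\Omega_n}g$.

Let $d\nu=|\widehat g|^2d\eta$. Carleson's theorem, applied to $S_{\Omega_n}g$, gives $\|\osc_{\Omega_n}g\|_2\lc\nu(\Omega_n)^{1/2}$. Let $\widetilde\nu$ be the image of $\nu$ under $W$. For every $u\in[W(n),W(n+1)]$, if $\mu_n>0$,
\[
\nu(\Omega_n)\le\nu[n-2,n]+\widetilde\nu[W(n),W(n)+7\mu_n]\le\nu[n-2,n]+7\mu_nM\widetilde\nu(u).
\]
The intervals $[W(n),W(n+1)]\subset[0,1]$ have lengths $\mu_n$ and do not overlap. Therefore
\[
\sum_n\mu_n^{1/2}\nu(\Omega_n)^{1/2}\lc\sum_n\mu_n^{1/2}\nu[n-2,n]^{1/2}+\int_0^1(M\widetilde\nu)^{1/2}\,du\lc\nu(\R)^{1/2},
\]
by the Cauchy--Schwarz inequality and the weak type $(1,1)$ bound for $M$.
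\end{proof}

The third estimate is a form of Hardy's inequality. In a $\kappa$-sparse family, almost every $x\in Q_0$ lies in a finite \emph{chain} $Q_0\supset Q_1\supset\dots\supset Q_\ell$, $\ell=\ell(x)$, and in no child of $Q_\ell$.

\begin{lemma}\label{hardy}
If $\cQ$ is $\kappa$-sparse, $G\ge0$ and $1\le p<\infty$, then
\[
\Big\|\sum_{Q\in\cQ}\big(\inf_QG\big)\one_Q\Big\|_p\le\frac{2^{1/p}}{1-\kappa^{1/p}}\|G\|_p .
\]
\end{lemma}

\begin{proof}
Let $E_{Q,d}$ be the set of $x\in Q$ whose chain ends $d$ generations after $Q$. For fixed $d$ these sets are disjoint, and $|E_{Q,d}|\le\kappa^d|Q|\le2\kappa^d|E_{Q,0}|$. Hence $\|\sum_Q(\inf_QG)\one_{E_{Q,d}}\|_p^p\le2\kappa^d\|G\|_p^p$. Take $p$th roots and sum over $d\ge0$.
\end{proof}

\section{Conclusion of the proofs of Theorems \ref{sparse} and \ref{order}}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{sparse}]
Put $w_Q(\xi)=\sup_{x\in Q}|R^+_{\xi,|Q|}f(x)|$. Suppose that $Q=Q_i$ has been selected, with ancestors $Q_0\supset\dots\supset Q_{i-1}$. Define
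\[
W_Q(u)=\sup\sum_jw_{Q_{i_j}}(\xi_j)^r,\qquad\Gamma_Q=\sup_uW_Q(u).
\]
The first supremum is over finite families of pairs $(\xi_j,i_j)$, $i_j\le i$, for which the intervals $[\xi_j,\xi_j+2/|Q_{i_j}|]$ are disjoint and contained in $(-\infty,u]$. The Cauchy--Schwarz inequality gives $\Gamma_{Q_0}^{1/r}\lc|Q_0|^{-1/2}\|f\|_2\lc a_{Q_0}$. All $\Gamma_Q$ will be finite, by induction and \eqref{recursion} below. Adding one interval to a family, we see that
\begin{equation}\label{super}
w_{Q_k}(\xi)^r\le W_Q[\xi,\xi+2/|Q_k|]\qquad(k\le i).
\end{equation}

Let $\Phi$ be given by Lemma \ref{conc} for $W_Q$, $Q$ and $g=f_Q$. We run the mirror image of this construction for $R^-$ at the same time, obtaining $\Gamma_Q^-$ and $\Phi^-$. By Corollary \ref{L2}, for a large absolute $C$ the set
\[
E_Q=\{x\in Q:V^rf_Q(x)>C\sqrt L\,a_Q\ \text{ or }\ \Phi(x)+\Phi^-(x)>Ca_Q\}
\]
has measure at most $|Q|/8$. The children of $Q$ are the maximal dyadic subintervals in which $E_Q$ has density greater than $1/4$. Their total length is at most $|Q|/2$, they cover almost all of $E_Q$, and each contains a point outside $E_Q$.

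We claim that every child $Q'$ of $Q$ satisfies
\begin{equation}\label{recursion}
\Gamma_Q\le\Gamma_{Q'}\le\Gamma_Q+C\Gamma_Q^{1/r'}a_Q+CL^{r/2}a_Q^r .
\end{equation}
The first inequality is clear. For the second, consider a family of intervals $I_j$ in the definition of $\Gamma_{Q'}$. A term with $i_j\le i$ is at most $W_Q[I_j]$, by \eqref{super}. For the other terms, fix $x'\in Q'\setminus E_Q$ and apply Lemma \ref{local} to $R^+_{\xi_j,|Q'|}-R^+_{\xi_j,|Q|}$. This gives $w_{Q'}(\xi_j)\le w_j+y_j$, where
\[
w_j^r=W_Q[\xi_j,\xi_j+2/|Q|],\qquad y_j=C\osc_{I_j}f_Q(x')+\tau_j,\qquad\|\tau\|_{\ell^2}\lc a_Q .
\]
If $I_j$ is not concentrated, then
\[
(w_j+y_j)^r\le2w_j^r+Cy_j^r\le W_Q[I_j]+Cy_j^r .
\]
If $I_j$ is concentrated, we use instead
\[
(w_j+y_j)^r\le W_Q[I_j]+CW_Q[I_j]^{1/r'}y_j+Cy_j^r .
\]
Now $\sum W_Q[I_j]\le\Gamma_Q$, and $\sum y_j^r\lc L^{r/2}a_Q^r$ since $x'\notin E_Q$. The middle terms sum to $O(\Gamma_Q^{1/r'}a_Q)$, by Lemma \ref{conc} for the oscillations and H\"older's inequality for the $\tau_j$. This proves \eqref{recursion}.

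Almost every $x\in Q_0$ has a finite chain $Q_0\supset\dots\supset Q_\ell$ and lies outside $E_{Q_\ell}$. Fix such an $x$, write $a_i=a_{Q_i}$, and put $X=\sum a_i+\sqrt L(\sum a_i^r)^{1/r}$. Summing \eqref{recursion} along the chain gives $\Gamma_{Q_\ell}\lc\Gamma_{Q_\ell}^{1/r'}X+X^r$. Hence $\Gamma_{Q_\ell}\lc X^r$, and in the same way $\Gamma^-_{Q_\ell}\lc X^r$.

Consider a finite family of disjoint intervals $I=[\xi,\xi']$. By the Cauchy--Schwarz inequality, those with $|I|<4/|Q_0|$ satisfy $\sum|S_If(x)|^2\lc a_0^2$. To any other $I$ assign the largest $i\le\ell$ with $|I|\ge4/|Q_i|$, and write
\[
S_I=R^+_{\xi,|Q_i|}+R^-_{\xi',|Q_i|}+B_I .
\]
When applied to $f$ at $x$, the first terms have $r$th powers with sum at most $\Gamma_{Q_\ell}$, and the second terms at most $\Gamma^-_{Q_\ell}$. The operator $B_I$ is $Q_i$-regular on $I$. Apply Lemma \ref{local} to the intervals with a given $i$, taking $x'\in Q_{i+1}\setminus E_{Q_i}$ if $i<\ell$, and $x'=x$ if $i=\ell$. For these intervals we get $\sum|B_If(x)|^r\lc L^{r/2}a_i^r$. Altogether $V^rf(x)\lc X$.
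\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
The lower bound was proved in Section \ref{lower}. For the upper bound we may assume that $f$ is bounded and compactly supported.

Let $p\ge3$. Since $V^r$ decreases in $r$, we may assume $r\le3$. Apply Theorem \ref{sparse} with $Q_0=[0,2^k)$ and $Q_0=[-2^k,0)$, and let $k\to\infty$. Lemma \ref{hardy}, for $M_2f$ in $L^p$ and for $(M_2f)^r$ in $L^{p/r}$, gives
\[
A_{p,r}\lc p+p^{1/r}\sqrt L\lc p+\sqrt{p/(r-2)} .
\]
For $2\le p\le3$, interpolation with Corollary \ref{L2} gives $A_{p,r}\lc\sqrt L$.

Finally let $p_*\le p<2$, and allow constants to depend on $p_*$. Put
\[
\beta=\min\Big\{\frac1{p'}-\frac1r,\ \frac1{2p_*'}\Big\}\approx p-r',\qquad\frac1{r_0}=\frac1{p_*'}-\beta,\qquad\frac1{r_1}=\frac12-\beta .
\]
Let $\Sigma_nf$ be the supremum of $\sum|S_{I_j}f|$ over families of at most $n$ disjoint intervals. For $1<q<2$ we have $\Sigma_nf\le n^{1/q}V^{q'}f$, so $\Sigma_n$ maps $L^{q,1}$ to $L^{q,\infty}$ with norm $O_q(n^{1/q})$. Real interpolation gives $\|\Sigma_nf\|_{p_*}\lc n^{1/p_*}\|f\|_{p_*}$. The $n$th largest increment in any family is at most $\Sigma_nf/n$, and $r_0>p_*$. Hence
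\[
\|V^{r_0}f\|_{p_*}^{p_*}\le\sum_{k\ge0}\big\|2^{-k/r_0'}\Sigma_{2^k}f\big\|_{p_*}^{p_*}\lc\sum_{k\ge0}2^{-k\beta p_*}\|f\|_{p_*}^{p_*}.
\]
So $A_{p_*,r_0}\lc\beta^{-1/p_*}$, while $A_{2,r_1}\lc\beta^{-1/2}$ by Corollary \ref{L2}. Fix a measurable choice of the intervals $I_j(x)$ and apply complex interpolation. We obtain $A_{p,\tilde r}\lc\beta^{-1/p}$, where $1/\tilde r=1/p'-\beta$. Since $\tilde r\le r$, the proof is complete.
\end{proof}

\section{Large exponents}\label{large}

We now prove the upper bound in Theorem \ref{asymp}. Let $V_nf$ be the supremum of $|m(D)f|$ over the multipliers
\[
m=\sum_{j=1}^n\alpha_j\one_{[\xi_{j-1},\xi_j]},\qquad\xi_0\le\dots\le\xi_n,\quad\|\alpha\|_{\ell^{r'}}\le1 .
\]
Separating the $n$ largest increments from the rest, we find that $V^rf\le V_{2n}f+n^{1/r-1/r_1}V^{r_1}f$ for $2<r_1<r$. As $A_{p,r_1}=O_{r_1}(p)$ for large $p$, it suffices to prove, for each fixed $n$, that
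\begin{equation}\label{fixedn}
\limsup_{p\to\infty}\,p^{-1}\|V_n\|_{L^p\to L^p}\le\Lambda_r .
\end{equation}
In this section constants may depend on $n$. We choose a small $\ep=1/d$ with $d$ an integer, then a large $K\ge d$, and then a large $q\ge K$. Constants do not depend on $\ep,K,q$ unless this is indicated.

With $\alpha_0=\alpha_{n+1}=0$ and $b_j=\alpha_j-\alpha_{j+1}$, the kernel of $m(D)$ is $\sum_{j=0}^nb_je(\xi_jz)/(2\pi iz)$, and $\sum|b_j|\le2n$. For a set $A$ of indices put $U_A(z)=\sum_{j\in A}b_je(\xi_jz)$.

\begin{lemma}\label{critical}
To each $m$ one can assign $O_\ep(1)$ critical scales with the following property. If $s<t$ and $[s,t]$ contains no critical scale, then $\{0,\dots,n\}$ splits into clusters such that
\begin{enumerate}
\item[(a)] $|\xi_i-\xi_j|\le\ep/t$ when $i$ and $j$ are in the same cluster;
\item[(b)] if $A$ is a union of clusters, the mean of $|U_A|$ over any interval of length $s$ in $[-2t,2t]$ is at most $\pi\Lambda_r+C\ep$.
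\end{enumerate}
\end{lemma}

\begin{proof}
The functions $w\mapsto|\sum_{j\in A}b_je(w_j)|$ on $\T^{n+1}$ are uniformly Lipschitz. Taking Fej\'er means, we get
\[
|U_A(z)|=\sum_{\nu\in\mathbb Z^{n+1},\ |\nu|_\infty\le R_0}c_{A,\nu}\,e((\nu\cdot\xi)z)+O(\ep),
\]
where $1\le R_0=O_\ep(1)$ and $c_{A,\nu}=O(1)$. Let $R$ be large in terms of $\ep$ and $R_0$. Call a scale $t'$ critical if $R^{-1}\le t'|\nu\cdot\xi|\le R$ for one of these $\nu$.

Suppose that $[s,t]$ contains no critical scale. Then each $|\nu\cdot\xi|$ is less than $1/(Rt)$ or greater than $R/s$. This applies to the differences $\xi_i-\xi_j$, and the first alternative defines the clusters. Moreover, for large $R$ the means of $|U_A|$ over all intervals of length at least $s$ in $[-d^{n+1}t,d^{n+1}t]$ agree up to $O(\ep)$. Indeed, the slow exponentials are close to $1$ there, and the fast ones have means $O(1/R)$.

By Dirichlet's theorem there are $u\in[s,d^{n+1}s]$ and integers $k_0\le\dots\le k_n$ with $|u\xi_j-k_j|\le\ep$. The mean of $|U_A|$ over $[0,u]$ is then
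\[
\int_0^1\Big|\sum_{j\in A}b_je(k_jz)\Big|\,dz+O(\ep).
\]
The $k_j$ of different clusters differ by at least $R-1$. So the order is preserved if we add an integer $0\le h<d^2$ to all $k_j$ with $j\notin A$. By \eqref{Lambda},
\[
\int_0^1\Big|\sum_{j\in A}b_je(k_jz)+e(hz)\sum_{j\notin A}b_je(k_jz)\Big|\,dz\le\pi\Lambda_r .
\]
Average over $h$. Since $\|d^{-2}\sum_he(hz)\|_{L^2(\T)}=\ep$, we obtain (b).
\end{proof}

Let $H$ be the Hilbert transform, with kernel $1/(\pi z)$, and $H^*$ its maximal truncation. We need the following version of Zygmund's inequality:
\begin{equation}\label{zyg}
\int_Q\exp(\gamma H^*g)\le C_\gamma|Q|\qquad\text{if }|g|\le\one_{3Q}\text{ and }\gamma<\pi/2 .
\end{equation}
For real $g$, the bound $\int_{5Q}\exp(\gamma|Hg|)\le C_\gamma|Q|$ follows from the periodic case \cite[Ch.~VII, Theorem 2.11]{Z}, since the two kernels differ locally by a bounded function. It extends to complex $g$ by taking real parts in finitely many directions. Outside $5Q$ the function $Hg$ is bounded. Finally, truncations of $Hg$ differ by $O(1)$ from Poisson integrals of $Hg$. So $\exp(\gamma H^*g)\lc M(\exp(\gamma|Hg|))$ by Jensen's inequality, and \eqref{zyg} follows from the boundedness of $M$ on $L^{1+\delta}$ for small $\delta>0$.

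Let $f$ be bounded and supported in $3Q_0$. We now put $a_Q=\inf_QM_qf$. For a dyadic interval $J\subset Q$ with center $c_J$, let
\[
Y_{Q,J}(\xi)=\frac1{2\pi i}\int_{3Q\setminus3J}\frac{f(y)e(-\xi y)}{c_J-y}\,dy .
\]

\begin{lemma}\label{step}
Let $N$ and $\ep$ be given. If $K$ is large enough, and then $q$ is large enough, the following holds for every dyadic $Q$ and every set $\Theta$ of at most $N$ frequencies. The dyadic intervals $J\subset Q$ for which {\rm(i)} or {\rm(ii)} fails have a union of measure at most $e^{-K}|Q|$.
\begin{enumerate}
\item[(i)] If the points $\zeta_j$ are $1/|J|$-separated, then $\big(\sum_j|Y_{Q,J}(\zeta_j)|^3\big)^{1/3}\le CKa_Q$.
\item[(ii)] Let $\Pi(y)=\sum_{\theta\in\Theta}\beta_\theta e(-\theta y)$ with $\sum|\beta_\theta|\le2n$, and let $\mu$ be the largest mean of $|\Pi|$ over a dyadic interval of length $|J|$ in $3Q$. Then
\[
\Big|\sum_\theta\beta_\theta Y_{Q,J}(\theta)\Big|\le(\mu/\pi+C\ep)Ka_Q .
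\]
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $|Q|=a_Q=1$. We construct a set of measure at most $e^{-K}$ such that (i) and (ii) hold whenever $J$ contains a point $x$ outside it.

Let $s=|J|$. By \eqref{kernel}, $Y_{Q,J}(\zeta)+e(-\zeta x)R^+_{\zeta,2s}f_Q(x)$ is the Fourier transform at $\zeta$ of the product of $f_Q$ with a function which is independent of $\zeta$ and is $O(s^{-1}(1+|x-y|/s)^{-2})$. Apply \eqref{sieve} on each dyadic interval of length $s$. Since $|R^+_{\zeta,2s}f_Q|\le\osc_{[\zeta,\zeta+1/s]}f_Q$, the left side of (i) is at most $V^3f_Q(x)+CM_2f_Q(x)$. This function has $L^K$ norm $O(K)$, by Theorem \ref{order} and because $q\ge K$. By Chebyshev's inequality it is at most $CK$ outside a set of measure $e^{-2K}$. This takes care of (i).

In view of (i), for (ii) we may restrict $\beta$ to an $\ep$-net in the $\ell^1$ norm and round $\mu$ up to a positive multiple of $\ep$. This leaves $O_{N,\ep}(1)$ pairs $(\beta,\mu)$. Fix one. Let $s_0\ge0$ be the infimum of the scales $\le1$ at which all dyadic means of $|\Pi|$ in $3Q$ are at most $\mu$. Only intervals with $|J|\ge s_0$ are relevant.

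Write $f_Q=f'+f''$, where $f'=f_Q\one_{\{|f|\le1+\ep\}}$. Let $g$ be the dyadic conditional expectation of $f'\Pi$ at scale $s_0$, with $g=f'\Pi$ if $s_0=0$. Then $|g|\le(1+\ep)\mu\one_{3Q}$. The function $f'\Pi-g$ is $O(1)$ and has mean zero on dyadic intervals of length $|J|$. Its integral against $(c_J-y)^{-1}$ outside $3J$ is therefore $O(1)$. Hence, for $x\in J$,
\[
\Big|\sum_\theta\beta_\theta Y_{Q,J}(\theta)\Big|\le\tfrac12H^*g(x)+\tfrac12H^*(f''\Pi)(x)+CMf''(x)+C .
\]
By \eqref{zyg}, the first term is at most $(1+\ep)^2\mu K/\pi$ outside a subset of $Q$ of measure $C_\ep e^{-(1+\ep/2)K}$. Since $\|f''\|_2^2\le3(1+\ep)^{2-q}$, the next two terms are at most $1$ outside a set of measure $C(1+\ep)^{2-q}$. Take the union of these sets over all pairs $(\beta,\mu)$, and choose first $K$ and then $q$ large.
\end{proof}

\begin{proof}[Proof of \eqref{fixedn}]
We build an $e^{-K}$-sparse family $\cQ$ with root $Q_0$, together with sets of frequencies $\Theta_Q$, starting from $\Theta_{Q_0}=\emptyset$. The children of $Q$ are the maximal intervals for which (i) or (ii) of Lemma \ref{step} fails, with $\Theta=\Theta_Q$. Along a chain write $a_i=a_{Q_i}$ and
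\[
Y_i=Y_{Q_i,\widehat Q_{i+1}},\qquad Z_i=\{\xi:|Y_i(\xi)|>\ep Ka_i\},
\]
where $\widehat Q_{i+1}$ is the dyadic interval of length $2|Q_{i+1}|$ containing $Q_{i+1}$. This interval satisfies (i) and (ii). By (i), $Z_i$ is covered by $O(d^3)$ intervals of length $1/|Q_{i+1}|$. Let $\Theta_{Q_i}$ be an $\ep/|Q_i|$-net for $Z_{i-d}\cup\dots\cup Z_{i-1}$, where sets with negative index are empty. It can be chosen with at most $N=O(d^5)$ points. Since $N$ does not depend on $K$ or $q$, Lemma \ref{step} applies at every step. We shall prove that
\begin{equation}\label{pointwise}
V_nf\le(\Lambda_r+C\ep)K\sum_{Q\in\cQ}a_Q\one_Q+C_\ep K\,M_qf\qquad\text{a.e. on }Q_0 .
\end{equation}

Fix $x$ with chain $Q_0\supset\dots\supset Q_\ell$, and fix $m$. Note that $a_0\le\dots\le a_\ell\le M_qf(x)$. Every dyadic $J\subset Q_\ell$ containing $x$ satisfies (i). Letting $J$ shrink to $x$, we find $|m(D)f_{Q_\ell}(x)|\lc KM_qf(x)$. Now consider the integral for $m(D)(f_{Q_i}-f_{Q_{i+1}})(x)$. Removing $3\widehat Q_{i+1}$ from its domain, and replacing $x$ in the denominator by the center of $\widehat Q_{i+1}$, causes an error $O(a_{i+1})$. Since $1\le\ep K$, we get
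\[
|m(D)f(x)|\le\sum_{i<\ell}|X_i|+C\ep K\sum_{i\le\ell}a_i+CKM_qf(x),\qquad X_i=\sum_jb_je(\xi_jx)Y_i(\xi_j).
\]
By (i) we always have $|X_i|\lc Ka_i$. We use this bound for two kinds of indices.

First, there are $O_\ep(1)$ indices for which $[|Q_{i+1}|,|Q_i|]$ contains a critical scale of $m$. They contribute $O_\ep(KM_qf(x))$.

Second, call $i$ \emph{new} for $j$ if $\xi_j\in Z_i$ but $\xi_j\notin Z_{i-d}\cup\dots\cup Z_{i-1}$. The indices which are new for a fixed $j$ are more than $d$ apart. As $a_i$ is nondecreasing, the sum of $a_i$ over them is at most $\ep\sum_{i\le\ell}a_i+a_\ell$. So their contribution is also acceptable.

Let $i$ be any other index. Apply Lemma \ref{critical} with $s=|Q_{i+1}|$ and $t=|Q_i|$. Let $A$ be the union of the clusters which contain some $j$ with $\xi_j\in Z_i$. The terms of $X_i$ with $j\notin A$ are $O(\ep Ka_i)$. Since $i$ is not new for any index, for each $j\in A$ there is $\theta_j\in\Theta_{Q_i}$ with $|\xi_j-\theta_j|\le2\ep/t$. The inequality $|e(\xi_jz)-e(\theta_jz)|\lc\ep|z|/t$ has two consequences. The first is
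\[
e(\xi_jx)Y_i(\xi_j)=e(\theta_jx)Y_i(\theta_j)+O(a_i).
\]
The second is that $\Pi(y)=\sum_{j\in A}b_je(\theta_j(x-y))$ differs from $U_A(x-y)$ by $O(\ep)$ on $3Q_i$. By Lemma \ref{critical}(b), property (ii) applies to $\Pi$ and $\widehat Q_{i+1}$ with $\mu\le\pi\Lambda_r+C\ep$. Hence $|X_i|\le(\Lambda_r+C\ep)Ka_i$, and \eqref{pointwise} follows.

Apply Lemma \ref{hardy} to \eqref{pointwise}, with $Q_0=[0,2^k)$ and $Q_0=[-2^k,0)$, and let $k\to\infty$. For $p>q$ this gives
\[
\|V_nf\|_p\le4^{1/p}\Big(\frac{(\Lambda_r+C\ep)K}{1-e^{-K/p}}+C_\ep K\Big)\|M_qf\|_p .
\]
By interpolation between $L^2$ and $L^\infty$ for the linearizations of $M$, the norm of $M_q$ on $L^p$ tends to $1$ as $p\to\infty$. So the left side of \eqref{fixedn} is at most $\Lambda_r+C\ep$. Letting $\ep\to0$ proves \eqref{fixedn}, and with it Theorem \ref{asymp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hunt}]
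We have $C_p\le A_{p,\infty}$. By Appendix \ref{transference}, $C_p$ is at least the norm of $S_{[-1,1]}$ on $L^p(\R)$. So the first assertion follows from Theorem \ref{asymp} and from \eqref{fixed} with $U(z)=e(z)-e(-z)$.

Let $f$ be periodic with $|f|\le1$, and let $Q_0=[0,1)$. On $Q_0$, the sum $S_Nf$ differs by $O(1)$ from the partial Fourier integral of $f_{Q_0}$ over $[-N-\frac12,N+\frac12]$. By \eqref{pointwise} with $n=1$ and $r=\infty$,
\[
\sup_N|S_Nf(x)|\le(4/\pi^2+C\ep)K\ell(x)+C_\ep K .
\]
Since $|\{\ell\ge k\}|\le e^{-Kk}$, this gives exponential integrability for every $\gamma<\pi^2/4$.

Conversely, let $f$ be the sign of the $N$th Dirichlet kernel. Then $S_Nf(0)=\|S_Nf\|_\infty=4\pi^{-2}\log N+O(1)$. By Bernstein's inequality, $S_Nf\ge S_Nf(0)-1$ on an interval of length $\gtrsim1/(N\log N)$. Thus $\int\exp(\gamma|S_Nf|)\gtrsim_\gamma N^{4\gamma/\pi^2-1}/\log N$, which is unbounded if $\gamma>\pi^2/4$.
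\end{proof}

\appendix
\section{Transference}\label{transference}

We recall the standard arguments, since we need them to preserve constants.

Let $f$ be a trigonometric polynomial, and let $\chi\ne0$ satisfy $\widehat\chi\in C_c^\infty(\R)$. For small $\delta>0$, the spectrum of $\chi(\delta x)f(x)$ lies within $1/4$ of the integers. Using intervals with half-integer endpoints, we see that the $r$-variation of this function on $\R$ is at least $|\chi(\delta x)|V^rf(x)$. Take $L^p$ norms and let $\delta\to0$. It follows that the constant for $\T$ is at most the constant for $\R$.

Conversely, let $\widehat f\in C_c^\infty(\R)$, and let $f_N(x)=\sum_kf(N(x+k))$. Its Fourier coefficients are $N^{-1}\widehat f(k/N)$. As $N\to\infty$ we have $N^{1/p}\|f_N\|_{L^p(\T)}\to\|f\|_{L^p(\R)}$, and the Riemann sums $S_{[N\xi,N\xi']}f_N(x/N)$ converge to $S_{[\xi,\xi']}f(x)$. Fatou's lemma gives the opposite inequality between the constants. It also shows that the norm of $S_{[-1,1]}$ on $L^p(\R)$ is at most $C_p$.

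Finally, each increment of the sequence $S_nf$ is a sum over two intervals, so its $r$-variation is at most $2V^rf$. If a trigonometric polynomial $f$ is modulated to have positive spectrum, the $r$-variation of its symmetric partial sums equals $V^rf$.

\end{document}
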